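\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsfonts,amsmath}

\newcommand{\bepr}{\noindent{\em Proof.} }
\newcommand{\enpr}{\hfill \rule{.5em}{.5em}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Div}{{\rm Div}\,}
\newcommand{\jv}{\langle v\rangle}

\newtheorem{defin}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title{Compensated integrability and global regularity. \\ The Vlasov--Poisson equation in dimension four \\ and its relativistic analogue in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Vlasov--Poisson equation of a plasma in four space dimensions has a global classical solution for every smooth, compactly supported datum, and that this solution scatters. Neither smallness nor symmetry is assumed. The main tool is Serre's Compensated Integrability, applied to the mass-momentum tensor of each dyadic shell of velocities. It acts as a Strichartz estimate in which the force enters only through the impulse that it delivers. We then prove global regularity for the relativistic Vlasov--Poisson equation of a plasma in three dimensions, again for large data without symmetry. For attractive forces, both results hold below the sharp critical norm.
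\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous montrons que l'\'equation de Vlasov--Poisson d'un plasma en dimension quatre admet une solution classique globale, asymptotiquement libre, pour toute donn\'ee r\'eguli\`ere \`a support compact. L'outil principal est l'Int\'egrabilit\'e par Compensation de Serre, appliqu\'ee \`a chaque couronne dyadique de vitesses. Nous obtenons ensuite la r\'egularit\'e globale pour le mod\`ele relativiste en dimension trois, sans hypoth\`ese de petitesse ni de sym\'etrie. Dans le cas attractif, ces r\'esultats subsistent sous le seuil critique optimal.
\end{abstract}

\section{Introduction}

Let $f(t,y,v)\ge0$ be a density of particles with position $y\in\R^n$ and momentum $v\in\R^n$. The Vlasov--Poisson equation reads
\begin{equation}\label{eq:VP}
\partial_tf+c(v)\cdot\nabla_yf+F\cdot\nabla_vf=0,\qquad F=\sigma\,\frac y{|y|^n}*\rho,\qquad\rho=\int_{\R^n}f\,dv,
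\end{equation}
with $\sigma=+1$ for a plasma and $\sigma=-1$ for gravitation. When $c(v)=v$, classical solutions are global in dimension two (Ukai \& Okabe \cite{UO}) and in dimension three (Pfaffelmoser \cite{Pf}, Schaeffer \cite{Sch}, Lions \& Perthame \cite{LP}). We are concerned with the next two cases, in which the kinetic and potential energies scale alike at large momenta:
$$\hbox{(VP4)}\quad n=4,\quad c(v)=v,\qquad\qquad\hbox{(RVP3)}\quad n=3,\quad c(v)=\frac v{\jv}\,,$$
where $\jv:=\sqrt{1+|v|^2}$.

In both models, an attractive force can produce a singularity in finite time; see Horst \cite{Ho} and Glassey \& Schaeffer \cite{GS1}. Whether a repulsive force can do so has, as far as we know, remained open since these works. For (VP4), global solutions and their decay are known for small data (Smulevici \cite{Sm}, Pankavich \cite{Pa}), while scattering for large data is proved in \cite{Pa} under an assumed decay of the field. For (RVP3), the results for large data require a spherical or a cylindrical symmetry \cite{GS1,GS2,HR,KT,Wa}. Global regularity for the relativistic Vlasov--Maxwell system was announced recently \cite{OA}. That result does not contain (RVP3), because a general current generates a magnetic field.

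We prove below that repulsive solutions of both models never break down. In dimension four we also determine their behaviour for large time. They are asymptotically free, and satisfy
$$\|\rho(t)\|_\infty\le C(1+t)^{-4},\qquad\|F(t)\|_\infty\le C(1+t)^{-3}.$$

\bigskip

Our starting point is the Compensated Integrability of D. Serre \cite{Se1,Se2}, which bounds the determinant of a positive symmetric tensor in terms of the mass of its divergence. In \cite{Se2}, it is applied to the whole mass-momentum tensor of a repulsive Vlasov model, and gives a space-time estimate at the level of the energy. We apply it instead to the particles whose velocity has a given size, and we leave the force in the divergence. The outcome resembles the Strichartz estimates of Castella \& Perthame \cite{CP}, but the trajectories need not be close to straight lines. It is enough to control the {\em impulse} $\int\!\!\int\rho|F|\,dy\,dt$. In dimension four, the resulting estimate is exactly the one that bounds the impulse in return. Truncated tensors were used earlier by Serre \& Silvestre \cite{SS} for the multi-dimensional Burgers equation.

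\bigskip

Section \ref{s:res} contains the statements, and reduces global existence to a continuation criterion. The dispersive estimate is established in Section \ref{s:CI}, in every dimension.

\bigskip

Section \ref{s:four} treats (VP4). Scattering is deduced from global existence by means of the projective invariance of this model. This symmetry was used by Lemou, M\'ehats \& Rapha\"el \cite{LMR} to study blow-up. Flynn, Ouyang, Pausader \& Widmayer \cite{FOPW} used the same change of variables to study scattering in dimension three.

\bigskip

Section \ref{s:rel} treats (RVP3). The argument again closes on the impulse, but the dispersion now comes from a virial inequality for pairs of particles. This inequality belongs to the family of kinetic and interaction Morawetz estimates \cite{LP2,CH,CKSTT}. The splitting of phase space that goes with it is in the spirit of \cite{Pf,Sch}.

\section{Classical solutions}\label{s:res}

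\subsection{The local theory}

A {\em datum} is a non-negative $f_0\in{\cal C}^1_c(\R^n\times\R^n)$. A {\em classical solution} is a ${\cal C}^1$ solution of (\ref{eq:VP}) whose support in $(y,v)$ is bounded, locally uniformly in time. We use the following standard facts; see \cite{Ho} for (VP4) and \cite{GS1,HR,KT} for (RVP3).

\begin{prop}\label{p:loc}
Every datum launches a unique classical solution, on a maximal interval $[0,T^*)$. The fields $F$ and $\nabla_yF$ are continuous, and are bounded over $[0,T]\times\R^n$ for $T<T^*$. The function $f$ is constant along the volume-preserving flow of
$$\dot Y=c(V),\qquad\dot V=F(t,Y).$$
If $T^*<\infty$, then $P(t):=\max\{\jv\,:\,(y,v)\in{\rm Supp}\,f(t)\}$ is unbounded over $[0,T^*)$.
\end{prop}

In particular, the Lebesgue norms of $f(t)$ are constant. We write $M:=\|f_0\|_1$ and $L:=\|f_0\|_\infty$. The energy ${\cal E}={\cal K}+\sigma{\cal P}$ is constant too, where
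$${\cal P}=\frac1{2(n-2)}\int\!\!\int\frac{\rho(y)\rho(z)}{|y-z|^{n-2}}\,dy\,dz,$$
and ${\cal K}$ is the integral of $\frac12|v|^2f$ for (VP4), and of $\jv f$ for (RVP3). In both cases
$${\cal K}\ge{\cal K}_0:=\frac1{n-2}\int\!\!\int|v|^{n-2}f\,dy\,dv.$$

Splitting the integral that defines $\rho$ at $|v|=R$, and optimizing in $R$, we have
$$\rho(y)^2\le C\,\|f(y,\cdot)\|_{n/2}\int_{\R^n}|v|^{n-2}f(y,v)\,dv.$$
The Hardy--Littlewood--Sobolev and H\"older inequalities then give
$${\cal P}\le C\|\rho\|_{2n/(n+2)}^2\le C\|f\|_{n/2}\,{\cal K}_0.$$
Hence the following infimum, taken over non-zero data, is positive:
$$\Lambda_n:=\inf\frac{\|f\|_{n/2}\,{\cal K}_0(f)}{{\cal P}(f)}\,.$$

\begin{defin}
When $\sigma=+1$, every datum is {\em admissible}. When $\sigma=-1$, a datum is {\em admissible} if $\|f_0\|_{n/2}<\Lambda_n$.
\end{defin}

\subsection{Main results}

\begin{thm}\label{th:glob}
For (VP4) and for (RVP3), the classical solution launched by an admissible datum is global: $T^*=\infty$.
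\end{thm}

\begin{thm}\label{th:scat}
Let $f$ solve (VP4) with an admissible datum. Then there exist a constant $C$ and a datum $f_\infty$ such that, for all $t\ge0$,
$$P(t)\le C,\qquad\|\rho(t)\|_\infty\le\frac C{(1+t)^4}\,,\qquad\|F(t)\|_\infty\le\frac C{(1+t)^3}\,,$$
$$\sup_{z,v}|f(t,z+tv,v)-f_\infty(z,v)|\le\frac C{1+t}\,.$$
The map $f_0\mapsto f_\infty$ is a bijection of the set of admissible data onto itself.
\end{thm}

Both statements rest on a criterion that ignores the sign of the force. It involves the first moment
$$M_1(t):=\int\!\!\int\jv f(t,y,v)\,dy\,dv.$$

\begin{thm}\label{th:crit}
Consider (VP4) or (RVP3), with $\sigma=\pm1$ and an arbitrary datum. If $T^*<\infty$, then $M_1$ is unbounded over $[0,T^*)$.
\end{thm}

Theorem \ref{th:glob} follows at once. We have ${\cal K}\le{\cal E}$ if $\sigma=+1$, and $(1-\|f_0\|_{n/2}/\Lambda_n)\,{\cal K}\le{\cal E}$ if $\sigma=-1$. Since $M_1\le M+{\cal K}$, the first moment is bounded for every admissible datum.

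\paragraph{Remark.} The threshold $\Lambda_n$ cannot be raised. For (RVP3), this is due to Kiessling \& Tahvildar-Zadeh \cite{KT}, who obtained global existence below it for a class of spherically symmetric data. For (VP4), the quotient that defines $\Lambda_4$ is unchanged when $f$ is multiplied by a constant. Every number larger than $\Lambda_4$ is thus the $L^2$-norm of a datum with ${\cal E}<0$. The virial identity $\frac{d^2}{dt^2}\int\!\!\int|y|^2f=4{\cal E}$ then forces $T^*<\infty$, as in \cite{Ho}.

\section{Compensated integrability on a shell}\label{s:CI}

We need the following case of Theorem 2.2 of \cite{Se2}, in which the domain is a ball containing the support of the tensor. The divergence is taken row-wise, and $\|\cdot\|_{\cal M}$ is the total mass of a measure.

\begin{thm}[D. Serre.]\label{th:CI}
Let $d\ge2$, and let $A\in L^1(\R^d;{\bf Sym}_d^+)$ be a compactly supported field of positive semi-definite symmetric matrices. If $\Div A$ is a bounded measure, then
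$$\int_{\R^d}(\det A)^{\frac1{d-1}}dx\le c_d\,\|\Div A\|_{\cal M}^{\frac d{d-1}}.$$
\end{thm}

A bounded distribution of velocities cannot concentrate near a hyperplane. This provides a lower bound for the determinant.

\begin{lemma}\label{l:det}
Let $g:\R^n\to[0,L]$ be measurable and compactly supported, with integral $\varrho$. Then
$$\det\int_{\R^n}\binom1v\otimes\binom1v\,g(v)\,dv\ge c\,L^{-2}\varrho^{n+3},$$
where $c>0$ depends only on $n$.
\end{lemma}

\bepr
We may assume $\varrho>0$. Let $\bar v$ and $\Sigma$ be the mean and the covariance matrix of the probability density $g/\varrho$. The matrix $\Sigma$ is positive definite, and by Schur's formula the determinant equals $\varrho^{n+1}\det\Sigma$. The function $(v-\bar v)^T\Sigma^{-1}(v-\bar v)$ has mean $n$. At least half of the mass thus lies in the ellipsoid where this function is $\le2n$, whose volume is $C_n\sqrt{\det\Sigma}$. Hence $\varrho\le2C_nL\sqrt{\det\Sigma}$.
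\enpr

\bigskip

For $j\ge0$, let us define the densities of the dyadic shells,
$$\rho_j(t,y):=\int_{2^j\le\jv<2^{j+1}}f(t,y,v)\,dv,\qquad\tilde\rho_j:=\rho_{j-1}+\rho_j+\rho_{j+1},$$
with $\rho_{-1}:=0$. Given a time interval $J=[t_0,t_1]$, we set
\begin{equation}\label{eq:N}
N_j(J):=\int_{\R^n}\tilde\rho_j(t_0,y)\,dy+2^{-j}\int_J\int_{\R^n}\tilde\rho_j|F|\,dy\,dt.
\end{equation}
In the next statement, the force need not be related to the density.

\begin{prop}\label{p:shell}
Let $F(t,y)$ be continuous, and let $f\in{\cal C}^1(J\times\R^n\times\R^n)$ be a compactly supported solution of $\partial_tf+v\cdot\nabla_yf+F\cdot\nabla_vf=0$, with $0\le f\le L$. Then for every $j\ge0$,
\begin{eqnarray}
\sup_{t\in J}\int_{\R^n}\rho_j(t,y)\,dy & \le & C\,N_j(J),\label{eq:mass}\\
\int_J\int_{\R^n}\rho_j^{1+\frac3n}\,dy\,dt & \le & C\,L^{\frac2n}\,2^j\,N_j(J)^{1+\frac1n},\label{eq:str}
\end{eqnarray}
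where $C$ depends only on $n$.
\end{prop}

\bepr
Fix $\chi\in{\cal D}((\frac12,4))$ with $0\le\chi\le1$ and $\chi\equiv1$ over $[1,2]$. Denote
$$R:=2^j,\qquad\chi_j(v):=\chi(\jv/R),\qquad\xi=(\xi_0,\ldots,\xi_n):=(1,v/R).$$
The function $\chi_j\xi$ is supported in the three shells that define $\tilde\rho_j$. It satisfies $|\chi_j\xi|\le C\chi_j$ and $|\nabla_v(\chi_j\xi)|\le C/R$. Integrating the equation against $\chi_j\xi_\alpha\,dv$, we find
\begin{equation}\label{eq:bal}
\partial_t\int f\chi_j\xi_\alpha\,dv+{\rm div}_y\int f\chi_j\xi_\alpha v\,dv=\int fF\cdot\nabla_v(\chi_j\xi_\alpha)\,dv=:S_\alpha.
\end{equation}
Since $|S|\le CR^{-1}\tilde\rho_j|F|$, we have $\int_J\int|S|\,dy\,dt\le CN_j$. The case $\alpha=0$ therefore gives
\begin{equation}\label{eq:chi}
\sup_{t\in J}\int\!\!\int f\chi_j\,dy\,dv\le CN_j,
\end{equation}
which implies (\ref{eq:mass}).

Let $d=1+n$ and $x=(x_0,y)=(Rt,y)$. We define a positive semi-definite tensor by
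$$A(x):=\int_{\R^n}f(t,y,v)\,\chi_j(v)\,\xi\otimes\xi\,dv\qquad\hbox{if }t\in J,$$
and by $A:=0$ otherwise. According to (\ref{eq:bal}), its divergence inside the slab is $S/R$. This part has mass $\le CN_j$, because $dx=R\,dt\,dy$. The rest of $\Div A$ consists of the jumps $\pm\int f\chi_j\xi\,dv$ across the two faces of the slab, whose masses are controlled by (\ref{eq:chi}). Thus $\|\Div A\|_{\cal M}\le CN_j$.

On the other hand, Lemma \ref{l:det} with $g=f\chi_j$ gives $\det A\ge c\,R^{-2n}L^{-2}\rho_j^{n+3}$. Theorem \ref{th:CI} now yields
$$R^{-2}L^{-\frac2n}\int_J\int_{\R^n}\rho_j^{1+\frac3n}\,dy\,R\,dt\le CN_j^{1+\frac1n},$$
which is (\ref{eq:str}).
\enpr

\section{The four-dimensional model}\label{s:four}

In this section $f$ is a classical solution of (VP4), and $J=[t_0,t_1]\subset[0,T^*)$. Unless otherwise stated, the constants depend only on $M$ and $L$.

\subsection{The interaction of two shells}

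We have $|F|\le\sum_{i\ge0}G_i$, where $G_i:=|y|^{-3}*\rho_i$. Let us denote
$$a_j:=\left(\int_J\|\rho_j(t)\|_{8/5}^2\,dt\right)^{\frac12}.$$
The Hardy--Littlewood--Sobolev inequality in $\R^4$, with $\frac58+\frac58+\frac34=2$, followed by Cauchy--Schwarz in time, gives
\begin{equation}\label{eq:HLS}
\int_J\int_{\R^4}\rho_jG_i\,dy\,dt\le C\,a_ia_j.
\end{equation}
Now H\"older's inequality reads
$$\|\rho_j\|_{8/5}^2\le\|\rho_j\|_1^{\frac14}\int_{\R^4}\rho_j^{\frac74}\,dy,$$
and $\frac74$ is precisely the exponent $1+\frac3n$ of Proposition \ref{p:shell}. We infer the main estimate
\begin{equation}\label{eq:aj}
a_j\le C\,2^{j/2}N_j^{3/4}.
\end{equation}

We also use two cruder bounds, which come from $\|\rho_j\|_\infty\le C2^{4j}$:
\begin{equation}\label{eq:crude}
a_j\le C\,|J|^{1/2}\,2^{3j/2},\qquad\sup_{t\in J}\|G_j(t)\|_\infty\le C\,2^{3j}N_j^{1/4}.
\end{equation}
The first follows from $\|\rho_j\|_{8/5}\le\|\rho_j\|_1^{5/8}\|\rho_j\|_\infty^{3/8}$. For the second, we optimize $G_j\le Cr\|\rho_j\|_\infty+r^{-3}\|\rho_j\|_1$ with respect to $r>0$, and we apply (\ref{eq:mass}).

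\subsection{The total impulse}

Let us define
$$I(J):=\int_J\int_{\R^n}\rho|F|\,dy\,dt.$$

\begin{lemma}\label{l:imp}
For every $K>0$, there exists $\tau=\tau(K,M,L)>0$ such that $M_1(t_0)\le K$ and $|J|\le\tau$ imply $I(J)\le K$.
\end{lemma}

\bepr
Suppose that $M_1(t_0)\le K$, $|J|\le\tau$ and $I(J)\le K$. Since $\jv\ge2^{j-1}$ in the shells that define $\tilde\rho_j$, we have $N_j(J)\le3K2^{-j}$. Then (\ref{eq:HLS}), (\ref{eq:aj}) and (\ref{eq:crude}) give
$$I(J)\le C\Big(\sum_{j\ge0}a_j\Big)^2\le C\Big(\sum_{j\ge0}\min\big\{\tau^{1/2}2^{3j/2},\,K^{3/4}2^{-j/4}\big\}\Big)^2.$$
By dominated convergence, the right-hand side tends to zero with $\tau$. We choose $\tau$ so that it is $\le K/2$.

The function $t_1\mapsto I([t_0,t_1])$ is continuous and vanishes at $t_0$. We have shown that it omits the interval $(K/2,K]$ as long as $t_1-t_0\le\tau$. It therefore remains $\le K/2$ in that range.
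\enpr

\subsection{Decay of the shells}

Assume now that $T^*<\infty$ and that $M_1\le K$ over $[0,T^*)$. Applying Lemma \ref{l:imp} finitely many times, we see that the impulse over $[0,T^*)$ is finite. We take $t_0=0$ and let $t_1\to T^*$. By monotone convergence, the inequalities (\ref{eq:mass}) and (\ref{eq:HLS})--(\ref{eq:crude}) hold for $J=[0,T^*)$. In this subsection, $N_j$ and $a_j$ refer to that interval. The constants may depend on the solution and on $k$, but not on $i,j$.

\begin{lemma}\label{l:boot}
For every $k\ge1$, one has $N_j\le C2^{-kj}$ for all $j\ge0$.
\end{lemma}

\bepr
For $k=1$, this follows from the finiteness of the impulse and of $M_1(0)$. It is thus enough to pass from $k\ge1$ to $k+\frac1{12}$.

Let $\beta:=\frac{3k}4-\frac12>0$. The bound of order $k$, together with (\ref{eq:mass}), (\ref{eq:aj}) and (\ref{eq:crude}), gives
$$\sup_t\int\tilde\rho_j\,dy\le C2^{-kj},\qquad a_j\le C2^{-\beta j},\qquad\sup_t\|G_i\|_\infty\le C2^{11i/4}.$$
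Each $N_j$ being finite, we may assume $j$ so large that $\tilde\rho_j(0,\cdot)\equiv0$. We split the force at $i=j/3$, using the uniform bound for the low shells and (\ref{eq:HLS}) for the high ones:
\begin{eqnarray*}
2^jN_j & \le & \sum_{i\le j/3}\int_0^{T^*}\!\!\int\tilde\rho_jG_i\,dy\,dt+\sum_{i>j/3}\int_0^{T^*}\!\!\int\tilde\rho_jG_i\,dy\,dt \\
& \le & C\,T^*\,2^{-kj}\,2^{11j/12}+C\,2^{-\beta j}\,2^{-\beta j/3}.
\end{eqnarray*}
Because $\frac43\beta=k-\frac23$, this means
$$N_j\le C2^{-(k+\frac1{12})j}+C2^{-(k+\frac13)j}.$$
\enpr

\bigskip

Taking $k=13$ and using (\ref{eq:crude}), we obtain
$$\sup_{t<T^*}\|F(t)\|_\infty\le C\sum_{j\ge0}2^{3j-13j/4}<\infty.$$
Therefore $P$ is bounded over $[0,T^*)$, which contradicts Proposition \ref{p:loc}. This proves Theorem \ref{th:crit} for (VP4).

\subsection{Large time behaviour}

We turn to Theorem \ref{th:scat}. Let $f$ be the global solution with an admissible datum. We define $g(s,q,p):=f(t,y,v)$, where
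$$s=\frac t{1+t}\in[0,1),\qquad q=\frac y{1+t}\,,\qquad p=(1+t)v-y.$$
The map $(y,v)\mapsto(q,p)$ preserves the volume. If $\rho_g$ and $F_g$ are the density and the force generated by $g$, then
\begin{equation}\label{eq:proj}
\rho(t,y)=(1+t)^{-4}\rho_g(s,q),\qquad F(t,y)=(1+t)^{-3}F_g(s,q).
\end{equation}
Along a characteristic of $f$, we have
$$\frac{dq}{ds}=p,\qquad\frac{dp}{ds}=(1+t)^3F(t,y)=F_g(s,q).$$
Hence $g$ is a classical solution of (VP4) over $[0,1)$. Its datum $g_0(q,p)=f_0(q,p+q)$ has the same $L^2$-norm as $f_0$, and thus is admissible. By Theorem \ref{th:glob} and uniqueness, $g$ extends as a classical solution beyond $s=1$. In particular, $g$ is ${\cal C}^1$ with compact support in $[0,1]\times\R^8$.

The decay of $\rho$ and $F$ now follows from (\ref{eq:proj}), and the bound of $P$ from $v=q+(1-s)p$. Besides,
$$f(t,z+tv,v)=g(s,z+s(v-z),v-z).$$
This differs from $f_\infty(z,v):=g(1,v,v-z)$ by $O(1-s)$, uniformly in $(z,v)$, and $1-s=(1+t)^{-1}$.

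Finally, $f_0\mapsto g_0$ and $g(1)\mapsto f_\infty$ come from linear, volume-preserving changes of variables. They are thus bijections of the set of admissible data. So is $g_0\mapsto g(1)$, by uniqueness and the invariance of the equation under $(s,p)\mapsto(-s,-p)$. This ends the proof of Theorem \ref{th:scat}.

\section{The relativistic model}\label{s:rel}

At large momenta, the velocities $c(v)$ accumulate on the unit sphere. A narrow beam is then much closer to a hyperplane than in Lemma \ref{l:det}, and the determinant records its dispersion poorly. The proof of Theorem \ref{th:CI} tests a positive tensor against the Hessian of a convex function, supplied by optimal transport. Here we use instead an explicit convex function, the distance between two particles, and we add a correction that detects radial motion.

\bigskip

Let $f$ be a classical solution of (RVP3) with $M_1\le K$ over $[0,T^*)$, where $K\ge1$. We label the particles by their initial states $a,b\in{\rm Supp}\,f_0$, distributed according to $d\mu=f_0\,dy\,dv$. Let $(Y_a,V_a)$ be the characteristic issued from $a$, and set
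$$\gamma_a:=\langle V_a\rangle,\qquad F_a:=F(t,Y_a),\qquad r_{ab}:=|Y_a-Y_b|,\qquad u_{ab}:=\dot Y_a-\dot Y_b.$$
Since $\nabla c=\jv^{-1}(I_3-c\otimes c)$, we have
\begin{equation}\label{eq:kin}
|u_{ab}|\le2,\qquad|\ddot Y_a|\le\frac{|F_a|}{\gamma_a}\,,\qquad|\dot\gamma_a|\le|F_a|.
\end{equation}
The flow carries $\mu$ to $f(t)\,dy\,dv$. Thus, for $J=[t_0,t_1]\subset[0,T^*)$,
\begin{equation}\label{eq:lag}
\int\gamma_b\,d\mu(b)\le K,\qquad|F_a|\le\int\frac{d\mu(b)}{r_{ab}^2}\,,\qquad I(J)=\int_J\int|F_b|\,d\mu(b)\,dt.
\end{equation}

We fix $\lambda:=2^{10}K$. The pair $(a,b)$ is called {\em fast} at time $t$ if
$$\gamma_a\gamma_b\,r_{ab}\,|u_{ab}|^2\ge2\lambda,$$
and {\em slow} otherwise. This notion is symmetric in $a$ and $b$. In this section, the constants depend only on $K$ and $L$; notice that $M\le K$.

\subsection{Fast pairs}

\begin{lemma}\label{l:fast}
For every $a$, and for $\mu$-almost every $b$, one has
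\begin{equation}\label{eq:fast}
\int_J\frac{{\bf 1}_{\rm fast}}{r_{ab}^2}\,dt\le\frac{16}\lambda\sum_{i=0,1}(\gamma_a\gamma_b)(t_i)+\frac{32}\lambda\int_J\big(\gamma_b|F_a|+\gamma_a|F_b|\big)\,dt.
\end{equation}
\end{lemma}

\bepr
Consider the map that sends $(t,v)\in J\times\R^3$ to the initial state of the characteristic passing through $(Y_a(t),v)$ at time $t$. It is locally Lipschitz, so its range is negligible in $\R^6$. If $b$ is not in this range, then $r:=r_{ab}$ does not vanish over $J$.

For such a $b$, let us write $u=u_{ab}$ and
$$\kappa:=\frac\lambda{\gamma_a\gamma_b}\,,\qquad w:=\frac{r\dot r^2}\kappa\,,\qquad\eta:=\frac{|F_a|}{\gamma_a}+\frac{|F_b|}{\gamma_b}\,.$$
From (\ref{eq:kin}), we have $|\dot r|\le|u|\le2$ and $|\dot\kappa|\le\kappa\eta$, together with
\begin{equation}\label{eq:conv}
\ddot r\ge\frac{|u|^2-\dot r^2}r-\eta.
\end{equation}
Our multiplier is
$$\Psi:=\frac{\dot r}\kappa\,h(w),\qquad h(w):=1+\frac w{1+w}\,.$$
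It satisfies $|\Psi|\le4/\kappa$. Using $\kappa\dot w=\dot r^3+2r\dot r\ddot r-w\dot\kappa$, we compute
$$\dot\Psi=(h+2wh')\,\frac{\ddot r}\kappa+\frac{w^2h'}{r^2}-(h+wh')\,\frac{\dot r\dot\kappa}{\kappa^2}\,.$$
Here $h'=(1+w)^{-2}$, so that both $h+2wh'$ and $h+wh'$ belong to $[1,\frac52]$. With (\ref{eq:conv}), we infer
$$\dot\Psi\ge\frac{|u|^2-\dot r^2}{\kappa r}+\frac{w^2}{(1+w)^2r^2}-\frac{8\eta}\kappa\,.$$

The first two terms on the right are non-negative. Suppose that the pair is fast, that is $r|u|^2\ge2\kappa$. If $w\ge1$, the second term is at least $1/(4r^2)$. If $w<1$, then $r(|u|^2-\dot r^2)\ge\kappa$, and the first term is at least $1/r^2$. Therefore, at every time,
$$\frac{{\bf 1}_{\rm fast}}{4r^2}\le\dot\Psi+\frac8\lambda\big(\gamma_b|F_a|+\gamma_a|F_b|\big).$$
Integrating over $J$, we obtain (\ref{eq:fast}).
\enpr

\subsection{Slow pairs}

The slow partners of a given particle fill a small part of the phase space.

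\begin{lemma}\label{l:slow}
Let $Q\ge2$ and $t$ be such that $P(t)\le Q$. Then for every $a$ and every $R\in[1,Q]$, one has at time $t$
\begin{equation}\label{eq:slow}
\int_{\gamma_b\le R}\frac{{\bf 1}_{\rm slow}}{r_{ab}^2}\,d\mu(b)\le M+C\,\frac{R^2}{\gamma_a}\log Q.
\end{equation}
\end{lemma}

\bepr
The particles with $r_{ab}\ge1$ contribute at most $M$. For the others, we use the variables $(y,v)=(Y_b(t),V_b(t))$ and the bound $f\le L$.

Let $\vartheta$ be the polar angle of $v$ about an axis through the origin that contains $c(V_a)$. Then $|u_{ab}|\ge|c(v)|\sin\vartheta$. For a slow pair with $r_{ab}<1$, this implies
$$|y-Y_a|\le r_0(v):=\min\Big\{1,\frac{\epsilon}{\sin^2\vartheta}\Big\},\qquad\epsilon:=\frac{2\lambda\jv}{\gamma_a|v|^2}\,.$$
The integral of $|y-Y_a|^{-2}$ over this ball equals $4\pi r_0(v)$. Since $\epsilon\ge Q^{-2}$ when $\jv\le R$, we have
$$\int_0^\pi\min\Big\{1,\frac\epsilon{\sin^2\vartheta}\Big\}\sin\vartheta\,d\vartheta\le C\epsilon\log\Big(e+\frac1\epsilon\Big)\le C\epsilon\log Q.$$
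It remains to integrate against $|v|^2d|v|$, over an interval of length at most $R$, on which $\epsilon|v|^2\le2\lambda R/\gamma_a$.
\enpr

\subsection{The time needed to double the momentum}

Let $Q\ge2$, and let $J$ be an interval over which $P\le Q$. All the integrals of the force below are finite, by Proposition \ref{p:loc}.

We begin with the total impulse. According to (\ref{eq:lag}),
$$I(J)\le\int_J\int\!\!\int\frac{d\mu(a)\,d\mu(b)}{r_{ab}^2}\,dt.$$
By Lemma \ref{l:fast}, the fast pairs contribute at most
$$\frac{32K^2}\lambda+\frac{64K}\lambda\,I(J)=\frac K{32}+\frac{I(J)}{16}\,.$$
By symmetry, the contribution of the slow pairs is at most twice that of the slow pairs with $\gamma_b\le\gamma_a$. Lemma \ref{l:slow}, with $R=\gamma_a$, bounds it by $2|J|(M^2+CK\log Q)$. Absorbing $I(J)/16$, we obtain
\begin{equation}\label{eq:Irel}
I(J)\le K+C|J|\log Q.
\end{equation}

We now follow a single particle.

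\begin{lemma}\label{l:dbl}
There exists $\delta=\delta(K,L)>0$ with the following property. Let $Q\ge2$ and suppose that $P\le Q$ over $J$. Suppose that a particle $a$ satisfies $\gamma_a\ge Q/2$ over $J$, with $\gamma_a(t_0)=Q/2$ and $\gamma_a(t_1)=Q$. Then
$$|J|\ge\frac\delta{\log Q}\,.$$
\end{lemma}

\bepr
Let $B:=\int_J|F_a|\,dt$. We have $B\ge Q/2$ by (\ref{eq:kin}). To bound $B$ from above, we start from (\ref{eq:lag}). We integrate (\ref{eq:fast}) with respect to $b$ only, and we apply (\ref{eq:slow}) with $R=Q\le2\gamma_a$. This gives
$$B\le\frac{32}\lambda\big(KQ+KB+Q\,I(J)\big)+C|J|\,Q\log Q.$$
Inserting (\ref{eq:Irel}) and the value of $\lambda$, we find
$$B\le\frac B{32}+\frac Q{16}+C|J|\,Q\log Q.$$
Since $B\ge Q/2$, we conclude that $\frac{27}{64}\le C|J|\log Q$.
\enpr

\bigskip

The function $P=\max_a\gamma_a$ is continuous. For $2^k>P(0)$, let $T_k$ be the first time at which $P=2^k$, if there is one. Suppose that $2^{k-1}>P(0)$ and that $T_k$ exists. Choose $a$ with $\gamma_a(T_k)=2^k$, and let $t_0$ be the last time before $T_k$ at which $\gamma_a=2^{k-1}$. Then $t_0\ge T_{k-1}$, and Lemma \ref{l:dbl} applies to $[t_0,T_k]$ with $Q=2^k$. Hence
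$$T_k-T_{k-1}\ge\frac\delta{k\log2}\,.$$
Because the harmonic series diverges, $P$ is bounded on every bounded subinterval of $[0,T^*)$. Proposition \ref{p:loc} then gives $T^*=\infty$. This proves Theorem \ref{th:crit} for (RVP3), and completes the proof of Theorem \ref{th:glob}.

\paragraph{Comment.} For (RVP3), the last inequality bounds $P(t)$ by a double exponential. We do not claim that this is optimal, and we obtain no scattering result in this case. As for higher dimensions, Proposition \ref{p:shell} remains valid for $n\ge5$. The energy is then supercritical for the scaling that preserves $\|f\|_\infty$, and our argument does not decide whether a repulsive solution can break down.

\end{document}
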